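\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\W}{{\mathbb W}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\smallskip\noindent$\rhd$ \emph{#1}}

\title{\textbf{Zero modes of Dirac operators,\\ matrix Aharonov-Casher transformations\\ and Hardy inequalities}}
\author{Claude}
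\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct zero modes of Dirac operators with an oscillating, matrix-valued Aharonov-Casher transformation. We show that every closed spin manifold of dimension four or five carries a metric with harmonic spinors. As far as we know, these were the last open dimensions in a conjecture of Hitchin and B\"ar. We also show that a Lorentz scalar potential can create a zero mode on $\R^d$ for every $d\ge3$, as conjectured for $d=3$ by Gontier and Van Den Bosch. Finally, we prove symmetry breaking in every dimension $d\ge2$ for the associated Keller problem, and for low-frequency ground states of the Soler equation.
\end{abstract}

\section{Introduction and main results}\label{Sec:Intro}

In the plane, a magnetic field can be absorbed by multiplying the spinor by a non-unitary diagonal matrix. This is the \emph{Aharonov-Casher transformation}~\cite{AC}. Dolbeault, Esteban and Loss~\cite{DEL} used it to reduce the Dirac-Coulomb problem with a solenoid to a weighted \emph{Hardy inequality}, proved by completing a square, whose equality case identifies the ground state. Here we use two loosely analogous tools to produce \emph{zero modes}. Our transformation matrices are close to the identity and oscillate rapidly. They absorb the potential up to a remainder, which can be of a type that is absent from the original operator. A Hardy inequality, or a quaternionic argument in one case, then provides a remainder whose zero modes survive the approximation.

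\medskip The first question is geometric. A \emph{harmonic spinor} on a closed Riemannian spin manifold is a nonzero element of the kernel of the Dirac operator. A conjecture which originates in the work of Hitchin~\cite{Hitchin}, and is formulated by B\"ar in~\cite{Baer}, asserts that every closed spin manifold of dimension at least $3$ has a metric with harmonic spinors.

\begin{thm}[Metrics with harmonic spinors]\label{Thm:Metric}
Let $(\cM,g_0)$ be a closed Riemannian manifold with a fixed spin structure, of dimension $d=4$ or of odd dimension $d\ge3$. For any nonempty open set $\mathcal O\subset\cM$ and any $\eps>0$, there is a smooth metric $g$ with harmonic spinors such that $g=g_0$ outside $\mathcal O$ and $(1+\eps)^{-1}g_0\le g\le(1+\eps)\,g_0$.
\end{thm}

Crowley, Schick and Steimle~\cite{CSS} proved that every closed spin manifold of dimension at least $6$ has a metric with harmonic spinors. Their theorem and Theorem~\ref{Thm:Metric} together give the full conjecture.

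\begin{cor}\label{Cor:HB}
Every closed spin manifold of dimension $d\ge3$ has a metric with harmonic spinors.
\end{cor}

The second question comes from relativistic quantum mechanics. Let $e_1,\dots,e_d$ be skew-Hermitian matrices with $e_je_k+e_ke_j=-2\,\delta_{jk}$, and set
\[
e(x):=\sum_jx_j\,e_j\,,\qquad D:=\sum_je_j\,\partial_j\,.
\]
Assume that they act on $\C^N$, $N=2^{\lfloor(d+1)/2\rfloor}$, and anticommute with a Hermitian matrix $\beta$ such that $\beta^2=1$. If $d=2$ we take $e_j=-i\,\sigma_j$ and $\beta=\sigma_3$. The Dirac operator of mass $1$ with a real \emph{Lorentz scalar potential} $V$ is
\[
H_V:=D+(1-V)\,\beta\,.
\]
If $V\in L^p(\R^d)$ with $p>d\ge2$, it is self-adjoint on $H^1(\R^d,\C^N)$, with essential spectrum $\R\setminus(-1,1)$: see~\cite[Proposition~2.1]{GV}. Gontier and Van Den Bosch~\cite{GV} proved that $H_V$ has no zero mode if $d\le2$ or if $V$ is radial. They conjectured that zero modes exist if $d=3$.

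\begin{thm}[Zero modes for scalar potentials]\label{Thm:Scalar}
For every $d\ge3$, there is a potential $V\in C_{\rm c}^\infty(\R^d,\R)$ such that $0$ is an eigenvalue of $H_V$.
\end{thm}

Their conjecture arose from the \emph{Keller problem}
\[
\Lambda(\nu):=\inf\big\{\lambda_1(V)\,:\,\|V\|_p\le\nu\big\}\,,\qquad\lambda_1(V):=\operatorname{dist}\big(0,\sigma(H_V)\big)\,.
\]
Let $\nu_*:=\inf\{\nu:\Lambda(\nu)=0\}$. By~\cite[Theorem~1.1]{GV}, the infimum $\Lambda(\nu)$ is always attained, and $\Lambda$ is a continuous decreasing bijection from $(0,\nu_*)$ onto $(0,1)$. With Theorem~\ref{Thm:Scalar}, the \emph{critical norm} $\nu_*$ is finite exactly when $d\ge3$. We call a function \emph{axisymmetric} if, after a rigid motion, it is invariant under the rotations of the plane $(x_1,x_2)$. Every radial function is axisymmetric.

\begin{thm}[Symmetry breaking]\label{Thm:Breaking}
Let $p>d\ge2$. There is a $\lambda_0\in(0,1)$ such that, if $\Lambda(\nu)<\lambda_0$, no optimal potential for $\Lambda(\nu)$ is axisymmetric.
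\end{thm}

Throughout, $\langle\cdot,\cdot\rangle$ is the real part of the Hermitian product. Consider the \emph{Soler equation}
\begin{equation}\label{Soler}
H_V\psi=\omega\,\psi\,,\qquad|V|^{p-2}\,V=\langle\psi,\beta\psi\rangle\,,\qquad\psi\in H^1(\R^d,\C^N)\setminus\{0\}\,.
\end{equation}
The action of a solution is $\frac1{2p}\|V\|_p^p$, and a \emph{ground state} is a solution of least action.

\begin{cor}[Ground states of the Soler equation]\label{Cor:Soler}
Let $p>d\ge2$ and $0<\omega<\lambda_0$. Then~\eqref{Soler} has ground states, and for none of them is $\langle\psi,\beta\psi\rangle$ axisymmetric.
\end{cor}

Theorems~\ref{Thm:Metric} and~\ref{Thm:Scalar} have a common proof. In the \emph{geometric case}, the generators are $e_1,\dots,e_d$, acting on the complex spinor module $E$. In the \emph{scalar case}, they are $e_1,\dots,e_d,\beta$, acting on $E=\C^N$. In both cases $\cC$ is the \emph{real} span of the products of an even number of generators, and $\cP$ is the space of Hermitian elements of $e_1\,\cC$. A product $e_I$ of $|I|$ distinct matrices $e_j$ is Hermitian if $|I|\equiv0,3$ mod $4$, and skew-Hermitian otherwise. Hence $\cP$ is spanned by
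\begin{equation}\label{span}
e_I\ \text{ with }|I|\equiv3\bmod4\quad\text{and, in the scalar case,}\quad\beta\,e_I\ \text{ with }|I|\equiv0\bmod4\,.
\end{equation}
Let $\cP_*$ be the span of the $e_I$ with $|I|=3$ in the geometric case, and $\cP_*:=\R\,\beta$ in the scalar case.

We need to carry a parameter along. Given an open ball $\Omega\subset\R^d$ and a closed ball $Z$ of a Euclidean space, a \emph{family} is a smooth function of $(z,x)\in Z\times\R^d$ with compact support in $Z\times\Omega$. The main tool of the paper is the following.

\begin{prop}[Matrix Aharonov-Casher transformation]\label{Prop:AC}
Let $d\ge3$. For any $\cP$-valued family $\V$ and any $\eps>0$, there are a $\cP_*$-valued family $\W$ and a $\cC$-valued family $U-1$ such that
\begin{equation}\label{ACineq}
|U-1|+|\W\,U-DU-\V|\le\eps\quad\text{on }Z\times\R^d\,.
\end{equation}
\end{prop}

In other words, the substitution $\psi=U\phi$ turns $D-\W$ into an operator whose coefficients are uniformly close to those of $D-\V$. A scalar potential can therefore imitate any $\cP$-valued potential. The same is true of a metric, because an oscillating metric imitates any $\cP_*$-valued potential. It remains to find a family $\V$ such that every nearby family of operators with the same algebraic structure contains a non-invertible one. For this we use the equality case of the next inequality.

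\begin{lem}[Conformal Hardy inequality]\label{Lem:Conformal}
Let $d\ge3$ and $t(x):=(1+|x|^2)^{-1}$. If $\psi\in H^1(\R^d,E)$ and $|x|\,D\psi\in L^2$, then
\begin{equation}\label{Conformal}
\int_{\R^d}\frac{|D\psi|^2}t\,dx\ge d^2\int_{\R^d}t\,|\psi|^2\,dx\,.
\end{equation}
In case of equality, $\psi=t^{d/2}\,\big(\zeta_1+e(x)\,\zeta_2\big)$ for some $\zeta_1$, $\zeta_2\in E$.
\end{lem}

Symmetry breaking rests on a second Hardy inequality, whose constant does not depend on the potential.

\begin{lem}[Hardy inequality for axisymmetric potentials]\label{Lem:Axial}
Let $p>d\ge2$ and $\rho:=(x_1^2+x_2^2)^{1/2}$. If $V\in L^p(\R^d,\R)$ depends on $(x_1,x_2)$ only through $\rho$, then
\begin{equation}\label{Axial}
\frac12\int_{\R^d}\frac{|\psi|^2}\rho\,dx\le\|\psi\|_2\,\|H_V\psi\|_2\quad\forall\,\psi\in H^1(\R^d,\C^N)\,.
\end{equation}
\end{lem}

We now turn to earlier work. Metrics with harmonic spinors were obtained on all closed spin manifolds by Hitchin~\cite{Hitchin} for $d\equiv0,\pm1$ mod $8$, by B\"ar~\cite{Baer} for $d\equiv3$ mod $4$, and in~\cite{CSS} for $d\ge6$. See~\cite{Seeger,Dahl} for results on spheres. The proofs in~\cite{Hitchin,CSS} use the topology of diffeomorphism groups, while~\cite{Baer} glues a Berger sphere into the manifold. We borrow the idea of gluing in a fixed model. Our proof does not show that the dimension of the kernel can be made arbitrarily large.

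The Keller problem for electrostatic potentials is studied in~\cite{DGPV}. For scalar potentials the closest work is~\cite{GV}, where symmetry breaking is observed numerically for $d=2$, and non-radiality at $\nu=\nu_*$ is derived from the conjecture for $d=3$. Its authors also report that a language model seems to have found a three-dimensional example. They do not describe it, and we have not seen it. The classical solitary waves of the Soler model~\cite{CV,ES} are found within an ansatz for which $\langle\psi,\beta\psi\rangle$ is radial. We make no claim about symmetry for $\omega$ close to $1$.

Several ingredients are taken from elsewhere. Lemma~\ref{Lem:Conformal} is the stereographic form of Friedrich's bound~\cite{Friedrich} on the sphere; see~\cite{FL} for related identities. Our model zero modes are modelled on those of Loss and Yau~\cite{LY} and Dunne and Min~\cite{DM}. The matrix $U$ is a corrector in the sense of homogenization~\cite{BLP}, and the generation of brackets by fast oscillations is standard in control theory. The quadratic effect of a helical perturbation of the metric on the Dirac operator is computed in~\cite{DLV}. The stability argument follows Colin de Verdi\`ere's use of Arnold's transversality hypothesis~\cite{CdV}. In Lemma~\ref{Lem:Axial}, the spin plays the role of the Aharonov-Bohm flux in~\cite{LW,DEL}. In the plane we use the primitive of the square of a zero mode, a device from the study of the Ising model~\cite{Smirnov,Park}.

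\medskip The Hardy inequalities are proved in Section~\ref{Sec:Hardy}. Section~\ref{Sec:AC} contains the proof of Proposition~\ref{Prop:AC} and the construction of oscillating metrics. The model problem is solved in Section~\ref{Sec:Model}, and Theorems~\ref{Thm:Metric} and~\ref{Thm:Scalar} follow in Section~\ref{Sec:Zero}. Section~\ref{Sec:Min} deals with symmetry breaking. A finite sum is evaluated in Appendix~\ref{App}.

\section{Hardy-like inequalities}\label{Sec:Hardy}

The first inequality comes from the completion of a square, the second from a decomposition in angular modes.

\begin{proof}[Proof of Lemma~\ref{Lem:Conformal}]
Write $\psi=t^{d/2}\Phi$, and assume first that $\psi$ is smooth and compactly supported. We multiply the identity
\[
|\nabla\Phi|^2-|D\Phi|^2=\sum_j\partial_j\langle\Phi,\partial_j\Phi+e_jD\Phi\rangle
\]
by $t^{d-1}$ and integrate by parts. Since $\nabla t=-2\,t^2x$ and $t\,|x|^2=1-t$, we get
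\[
\int t^{d-1}\big(|\nabla\Phi|^2-|D\Phi|^2\big)=(d-1)\int t^d\Big(2\,\langle\Phi,e(x)D\Phi\rangle+d\,(1-2t)\,|\Phi|^2\Big)\,.
\]
Moreover $D\psi=t^{d/2}(D\Phi-d\,t\,e(x)\Phi)$ and $\sum_j|\partial_j\Phi+\frac1de_jD\Phi|^2=|\nabla\Phi|^2-\frac1d|D\Phi|^2$. Therefore
\begin{equation}\label{Square}
\int\Big(\frac{|D\psi|^2}t-d^2\,t\,|\psi|^2\Big)=\frac d{d-1}\sum_j\int t^{d-1}\,\big|\partial_j\Phi+\tfrac1d\,e_jD\Phi\big|^2\,.
\end{equation}
This extends to compactly supported $\psi\in H^1$. In general we truncate at radius $R$. The derivative of the cut-off contributes $O(\|\psi\|_{L^2(|x|>R)})$ to $\|t^{-1/2}D\psi\|_2$. By Fatou's lemma, \eqref{Square} holds with $\ge$, which proves~\eqref{Conformal}.

In case of equality, $\partial_j\Phi=e_j\Xi$ with $\Xi:=-\frac1dD\Phi$. Then $e_j\partial_k\Xi=e_k\partial_j\Xi$, that is, $e_j\partial_j\Xi=-e_k\partial_k\Xi$ for $j\ne k$. With three distinct indices, this forces $\nabla\Xi=0$.
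\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lem:Axial}]
In polar coordinates $(\rho,\theta)$, let $e_\rho:=\cos\theta\,e_1+\sin\theta\,e_2$, $e_\theta:=\partial_\theta e_\rho$ and $\Sigma:=i\,e_1e_2$. The angular momentum $\mathsf L:=-i\,\partial_\theta+\frac12\Sigma$ has spectrum $\Z+\frac12$ and commutes with $e_\rho$, $e_\theta$ and $H_V$. We have
\begin{equation}\label{AB}
H_V=\mathsf A+\mathsf B\,,\quad\mathsf A:=e_\rho\Big(\partial_\rho+\frac1{2\rho}\Big)+\sum_{k\ge3}e_k\,\partial_k+(1-V)\,\beta\,,\quad\mathsf B:=i\,e_\theta\,\frac{\mathsf L}\rho\,.
\end{equation}
The symmetric operator $\mathsf A$ anticommutes with the Hermitian involution $i\,e_\theta$. Let $\psi\in C^\infty_{\rm c}(\{\rho>0\})$, and write $\psi=\sum_j\psi_j$ with $\mathsf L\psi_j=j\,\psi_j$. Then
\[
j\int\frac{|\psi_j|^2}\rho=\int\langle i\,e_\theta\psi_j,H_V\psi_j\rangle\,.
\]
Since $|j|\ge1/2$, Inequality~\eqref{Axial} follows by summation and the Cauchy-Schwarz inequality. Such spinors $\psi$ are dense in $H^1$, and Fatou's lemma concludes the proof.
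\end{proof}

\section{The Aharonov-Casher transformation}\label{Sec:AC}

\begin{proof}[Proof of Proposition~\ref{Prop:AC}]
We say that a family $\V$ is \emph{reachable} if the conclusion holds for every $\eps>0$. A subspace $\cE\subset\cP$ is reachable if all $\cE$-valued families are. Clearly $\cP_*$ is reachable, and we enlarge it one dimension at a time.

\step{Composition.} Assume that for every $\eps>0$ there are a reachable family $\V'$ and a $\cC$-valued family $U'-1$ with $|U'-1|+|\V'U'-DU'-\V|\le\eps$. Then $\V$ is reachable. Indeed, fix $\V'$ and $U'$, and let $(\W,U'')$ satisfy~\eqref{ACineq} for $\V'$ with accuracy $\eps''$. With $U=U''U'$ we have
\[
\W\,U-DU=(\W\,U''-DU'')\,U'-\sum_je_j\,U''\,\partial_jU'=\V'U'-DU'+O(\eps'')\,,
\]
and $\eps''$ can be taken as small as we wish.

\step{Oscillations.} Let $\cE$ be reachable. Let $w(z,x,y)$ be a real trigonometric polynomial in $y\in(\R/2\pi\Z)^d$ whose coefficients are $\cE$-valued families. We denote by $[\,\cdot\,]$ the mean in $y$, and define $G$ by
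\[
G\,1=0\,,\qquad G\,e^{ik\cdot y}=\frac{i\,e(k)}{|k|^2}\,e^{ik\cdot y}\quad\text{if }k\ne0\,,
\]
so that $D_yGf=f-[f]$. Set
\[
U_0:=1\,,\qquad U_j:=G(w\,U_{j-1})\,,\qquad\mu_j:=[w\,U_{j-1}]\,.
\]
Since $G=D_y(-\Delta_y)^{-1}$, each $U_j$ is $\cC$-valued. Assume that $\mu_1=\dots=\mu_{n-1}=0$. For an $\cE$-valued family $\V$, put
\[
\V':=\V+\eps^{1-n}\,w\,,\qquad U':=\sum_{j=0}^n\eps^j\,U_j\,,\qquad\text{evaluated at }y=x/\eps^n\,.
\]
Then $\V'$ is $\cE$-valued, $U'=1+O(\eps)$ and, uniformly,
\[
DU'=\sum_{j=1}^n\eps^{j-n}\,(w\,U_{j-1}-\mu_j)+O(\eps)\,,\qquad\V'U'=\V+\sum_{j=1}^n\eps^{j-n}\,w\,U_{j-1}+O(\eps)\,.
\]
By the first step, $\V+\mu_n$ is reachable. In the next two steps, $f$ is an arbitrary real-valued family, and $\chi\in C^\infty_{\rm c}(\Omega,\R)$ equals $1$ on its support.

\step{From $\beta$ to products of three matrices.} In the scalar case, assume that $\beta\in\cE$. In the variables $(y_1,y_2,y_3)$, let
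\begin{equation}\label{freq}
k_1=(1,0,0)\,,\quad k_2=(0,1,0)\,,\quad k_3=(1,0,1)\,,\quad k_4=(-2,-1,-1)\,,
\end{equation}
and take $w=v\,\beta$ with
\[
v:=\chi\sum_{a=1}^3\cos(k_a\cdot y)+f\,\sin(k_4\cdot y)\,.
\]
The integer relations between these frequencies are the multiples of $k_1+k_2+k_3+k_4=0$. No sum of an odd number of the vectors $\pm k_a$ vanishes, so $\mu_1=\mu_3=0$. We also have $\mu_2=-[v\,Gv]=0$, because the symbol of $G$ is odd.

Since $\beta$ anticommutes with $G$, we have $\mu_4=[v\,G\,v\,G\,v\,G\,v]$. This matrix is a real combination of $e_1$, $e_2$, $e_3$ and $e_1e_2e_3$. It is Hermitian because $G$ is symmetric, so only the last term is present. Now $e(k)\,e(k')\,e(k'')$ equals $\det(k,k',k'')\,e_1e_2e_3$ plus a combination of the $e_j$. Quadruples of frequencies made of two opposite pairs give a zero determinant. The other quadruples with zero sum are the permutations of $\pm(k_1,k_2,k_3,k_4)$. For a permutation $(a,b,c,l)$ of $(1,2,3,4)$ we have $\det(-k_l,k_a+k_b,k_a)=-\det(k_a,k_b,k_c)$, and the product of the amplitudes is $f/(16\,i)$. Adding the conjugate terms, we obtain
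\begin{equation}\label{S}
\mu_4=\frac{S}8\,f\,e_1e_2e_3\,,\qquad S:=\sum_{(a,b,c,l)}\frac{\det(k_a,k_b,k_c)}{|k_a|^2\,|k_a+k_b|^2\,|k_l|^2}\,.
\end{equation}
By Appendix~\ref{App}, $S=-1/9$. Thus $\cE+\R\,e_1e_2e_3$ is reachable. The same argument applies to any three coordinates.

\step{Longer products.} In both cases we may now assume that $\cE$ contains $\cP_*$ and all $e_I$ with $|I|=3$. Let $A\in\cE$ be one of the matrices~\eqref{span}, let $B=e_I$ with $|I|=3$, and let $j$ be an index. Assume that no index occurs twice in $A\,e_jB$. This product is then Hermitian, so it equals $-B\,e_jA$. With $w=\chi\,A\cos y_j+f\,B\sin y_j$ we find
\[
\mu_1=0\,,\qquad\mu_2=\tfrac12\,f\,(A\,e_jB-B\,e_jA)=f\,A\,e_jB\,.
\]
Hence $\cE+\R\,A\,e_jB$ is reachable. By induction we obtain all the matrices~\eqref{span}.
\end{proof}

Let $X:=\dot H^{1/2}(\R^d,E)$, regarded as a real Hilbert space, so that $D$ is an isomorphism from $X$ onto its dual $X^*$. We write $\|\cdot\|$ for the norm of operators from $X$ to $X^*$. By the Sobolev and Rellich theorems, a potential $\V\in L^d$ is compact from $X$ to $X^*$, with $\|\V\|\le C\,\|\V\|_d$.

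Let $Q$ be a formally symmetric first order differential operator whose coefficients are smooth, supported in $\Omega$ and bounded by $\eps$. Then
\begin{equation}\label{Small}
\|Q\|\le C_\Omega\,\eps\,.
\end{equation}
Indeed, $Q$ is $O(\eps)$ from $H^1$ to $L^2$, hence from $L^2$ to $H^{-1}$ by symmetry. We interpolate, and use that multiplication by a cut-off maps $X$ into $H^{1/2}$. In particular, \eqref{ACineq} implies
\begin{equation}\label{Conj}
\sup_{z\in Z}\big\|U_z^*(D-\W_z)\,U_z-(D-\V_z)\big\|=O(\eps)\,.
\end{equation}

In the geometric case, we still have to produce $\W$ from a metric. Let $P$ be a smooth real $d\times d$ matrix function, close to the identity and equal to it outside a compact subset of $\Omega$. Let $g$ be the metric for which the vector fields $E_a=\sum_jP_{aj}\,\partial_j$ are orthonormal. In this frame, the Dirac operator of $g$ is $\sum e_aE_a+\frac14\sum g(\nabla_{E_a}E_b,E_c)\,e_ae_be_c$: see~\cite[Chapter~II]{LM}. Conjugation by the square root of the volume density turns it into
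\begin{equation}\label{Dg}
D_g=\sum_{a,j}e_a\Big(P_{aj}\,\partial_j+\tfrac12\,(\partial_jP_{aj})\Big)+\frac18\sum_{a,b,c\text{ distinct}}g\big([E_a,E_b],E_c\big)\,e_ae_be_c\,,
\end{equation}
which is symmetric for the Lebesgue measure.

\begin{lem}\label{Lem:Metric}
In the geometric case, let $\W$ be a $\cP_*$-valued family. There are families $P-1$, tending uniformly to $0$, along which $\sup_z\|D_{g_z}-(D-\W_z)\|\to0$.
\end{lem}

\begin{proof}
Write $\W=-\frac12\sum_If_I\,e_ae_be_c$, where $I=(a,b,c)$ runs over the triples with $a<b<c$. Choose distinct positive integers $n_I$, and $\chi\in C_{\rm c}^\infty(\Omega,\R)$ equal to $1$ on the supports of the $f_I$. Let $S_I$ and $S_I'$ act as $\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ on the coordinates $(b,c)$, and as $0$ on the others. We set
\[
h:=\sum_I\Big(\chi\,\cos(n_Iy_a)\,S_I+\frac{f_I}{n_I}\,\sin(n_Iy_a)\,S_I'\Big)\,,\qquad P:=1+\eps\,h\big|_{y=x/\eps^2}\,.
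\]
The rows of $h$ are divergence free in $y$. By~\eqref{Small}, the first sum in~\eqref{Dg} is therefore $D+O(\eps)$. The second one equals
\[
\frac14\sum_{a,b,c\text{ distinct}}\ \sum_jP_{aj}\,\big(\partial_jP\;P^{-1}\big)_{bc}\,e_ae_be_c\,.
\]
As $\partial_jP$ is symmetric, we may replace $P^{-1}$ by $P^{-1}-1=-\eps\,h+O(\eps^2)$. This gives
\[
-\frac14\sum_{a,b,c\text{ distinct}}\big(\partial_{y_a}h\;h\big)_{bc}\,e_ae_be_c+O(\eps)\,.
\]
Different triples have different frequencies, so the mean in $y$ of the main term is $\frac12\sum_If_I\,e_ae_be_c=-\W$. Its oscillating part is bounded, supported in $\Omega$, and tends weakly to $0$, uniformly in $z$. Since $X$ embeds compactly in $L^2(\Omega)$, this part tends to $0$ in the norm $\|\cdot\|$.
\end{proof}

\section{The model problem}\label{Sec:Model}

We first record the algebraic structure shared by all our operators. Let $\cJ$ be the algebra of the \emph{real-linear} maps of $E$ which commute with $\cC$. It is stable under transposition and under the involution $J\mapsto\hat J:=e_1Je_1^{-1}$. Since $\cC$ is a unital algebra stable under transposition, it is the commutant of $\cJ$. Hence
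\begin{equation}\label{Bicommutant}
\cP=\big\{A\in\operatorname{End}_\R(E)\,:\,A\text{ is symmetric and }AJ=\hat JA\ \ \forall\,J\in\cJ\big\}\,.
\end{equation}
The elements of $\cJ$ act pointwise on $X$ and $X^*$. A bounded symmetric operator $T:X\to X^*$ is \emph{admissible} if $TJ=\hat JT$ for all $J\in\cJ$. The operators $D$, $D_g$ and the $\cP$-valued potentials are admissible. So is $U^*TU$ if $T$ is admissible and $U$ is as in Proposition~\ref{Prop:AC}.

In this section we identify $X^*$ with $X$ by the Riesz map, which commutes with $\cJ$. Let $\V_0\in L^d(\R^d,\cP)$. Then $T_0:=D-\V_0$ is a Fredholm operator. Let $\Pi$ be the orthogonal projection onto $K:=\ker T_0$, and $\Pi':=1-\Pi$. Both projections commute with $\cJ$. For an admissible $T$ close to $T_0$, eliminating the component in $K^\perp$ gives the operator on $K$
\begin{equation}\label{Schur}
F(T):=\Pi T\Pi-\Pi T\Pi'\,(\Pi'T\Pi')^{-1}\,\Pi'T\Pi=\Pi\,(T-T_0)\,\Pi+O\big(\|T-T_0\|^2\big)\,.
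\end{equation}
It depends continuously on $T$, and $\dim\ker T=\dim\ker F(T)$. It belongs to the space $\cF$ of the symmetric operators $F$ on $K$ with $FJ=\hat JF$ for all $J\in\cJ$.

From now on we assume that $d\ge3$ and, in the geometric case, that $d=4$ or $d$ is odd.

\begin{lem}\label{Lem:Seed}
There are $\V_0\in L^d(\R^d,\cP)$ and $x_0\in\R^d$ such that $K\ne\{0\}$, the elements of $K$ are continuous, and the map $\phi\mapsto\phi(x_0)$ is injective on $K$.
\end{lem}

\begin{proof}
\step{Odd dimensions, and even dimensions in the scalar case.} Let $n=\lfloor d/2\rfloor$. The matrices $e_{2k-1}e_{2k}$, $k\le n$, commute with each other. They commute with $e_d$ if $d$ is odd, and with $\beta$ if $d$ is even. Let $\zeta$ be a common eigenvector of these $n+1$ matrices. Replacing $\zeta$ by $e_{2k}\zeta$ when needed, we may assume that $e_{2k-1}e_{2k}\,\zeta=i\,\zeta$ for all $k$. With $\mathsf I$ the standard complex structure of $\R^{2n}$, this gives $e(\mathsf Iu)\,\zeta=-i\,e(u)\,\zeta$. Hence $e(u)\,e(\mathsf Iu)\,\zeta=i\,\zeta$ for every unit vector $u\in\R^{2n}$.

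For almost every $x$, let $u$ be the direction of $(x_1,\dots,x_{2n})$. If $d$ is even, then $d\ge4$ and we can choose measurably a unit vector $v$ orthogonal to $u$ and $\mathsf Iu$. Set
\[
a(x):=\pm\,e(u)\,e(\mathsf Iu)\,e_d\quad(d\text{ odd})\,,\qquad a(x):=\pm\,\beta\,e(u)\,e(\mathsf Iu)\,e(v)\,e(\mathsf Iv)\quad(d\text{ even})\,,
\]
with the sign for which $a(x)\,\zeta=\zeta$. The matrix $a(x)$ is unitary, belongs to $\cP$ and commutes with $e(x)$. Let $\V_0:=d\,t\,a$. The spinor $\psi_0:=t^{d/2}\,(1-e(x))\,\zeta$ is in $H^1$ and satisfies $D\psi_0=d\,t\,\psi_0$ and $a\,\psi_0=\psi_0$. Thus $\psi_0\in K$.

Any $\phi\in K$ satisfies $|D\phi|=d\,t\,|\phi|$, and $\int t\,|\phi|^2$ is finite because $t\in L^d$. So $\int|D\phi|^2/t$ is finite, which means that $\widehat{D\phi}\in H^1$. The classical Hardy inequality in the Fourier variable gives $\phi\in L^2$, hence $\phi\in H^1$. Therefore $\phi$ realizes equality in~\eqref{Conformal}, and $\phi=t^{d/2}(\zeta_1+e(x)\,\zeta_2)$. At $x=0$, the relation $|D\phi|=d\,t\,|\phi|$ reads $|\zeta_2|=|\zeta_1|$. Thus $\phi(0)=0$ implies $\phi=0$.

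\step{Dimension four in the geometric case.} We identify $\R^4$ with the quaternions $\HH$, with standard basis $(\epsilon_j)$, and $E$ with $\HH^2$, in such a way that $e(v)(\phi,\xi)=(-\bar v\,\xi,v\,\phi)$. The elements of $\cP$ are the maps $(\phi,\xi)\mapsto(\bar v\,\xi,v\,\phi)$. For the potential given by $v\in C_{\rm c}^\infty(\R^4,\HH)$, we have $K=\ker L\oplus\ker L^*$ with
\[
L:=\sum_j\epsilon_j\,\partial_j-v\,,\qquad L^*=-\sum_j\bar\epsilon_j\,\partial_j-\bar v\,.
\]
Both kernels are right $\HH$-modules. They have the same dimension, since $L$ is a compact perturbation of an isomorphism. Their nonzero elements are smooth and, by unique continuation~\cite{Aronszajn}, do not vanish on any nonempty open set.

Let $r\mapsto R(r)$ be a smooth path in $GL_4(\R)$ with $R=\operatorname{diag}(1,1,-1,-1)$ for $r\le1$ and $R=r^{-4}\,\mathrm{Id}$ for $r\ge2$. The function $\psi(x):=\overline{R(|x|)\,x}$ is in $H^1$ and vanishes only at the origin. Moreover $\sum\epsilon_j\partial_j\psi=0$ for $|x|\le1$ and for $|x|\ge2$. So $v:=(\sum\epsilon_j\partial_j\psi)\,\psi^{-1}$ is in $C_{\rm c}^\infty$ and has $K\ne\{0\}$.

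Among all $v\in C^\infty_{\rm c}$ with $K\neq\{0\}$, we now choose one for which $\dim K$ is minimal. Fix nonzero elements $\psi\in\ker L$ and $\xi\in\ker L^*$, and a ball $B$ on which neither vanishes. Given $\eta\in C^\infty_{\rm c}(B,\HH)$ and a small $s\in\R$, the function $\psi+s\,\eta$ is a zero mode for
\[
v_s:=v+s\,(L\eta)\,(\psi+s\,\eta)^{-1}\,.
\]
By minimality, the operator~\eqref{Schur} associated with $v_s$ vanishes. At first order in $s$ we get
\[
\int\big\langle\xi\,c,\,(L\eta)\,q\big\rangle=0\,,\qquad q:=\psi^{-1}\phi\,,
\]
for all $\phi\in\ker L$ and $c\in\HH$. As $\eta$ is arbitrary, $L^*(\xi\,c\,\bar q)=0$ in $B$, that is, $\sum_j\bar\epsilon_j\,\xi\,c\;\partial_j\bar q=0$. At each point of $B$, the product $\xi\,c$ is an arbitrary quaternion. The sixteen maps $y\mapsto\bar\epsilon_j\,y\,\epsilon_k$ are linearly independent over $\R$, so $q$ is constant in $B$. By unique continuation, $\phi\in\psi\,\HH$. Hence $\ker L=\psi\,\HH$ and $\ker L^*=\xi\,\HH$, and any $x_0\in B$ has the required property.
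\end{proof}

\begin{prop}[Stable zero modes]\label{Prop:Stable}
There are balls $\Omega$ and $Z$, a $\cP$-valued family $\V$ and a number $\delta>0$ with the following property. If $T_z$ is admissible, depends continuously on $z\in Z$, and satisfies $\|T_z-(D-\V_z)\|\le\delta$ for all $z$, then $\ker T_z\ne\{0\}$ for some $z\in Z$.
\end{prop}

\begin{proof}
Take $\V_0$ and $x_0$ from Lemma~\ref{Lem:Seed}. We claim that the linear map $\W\mapsto\Pi\,\W\,\Pi$ from $C_{\rm c}^\infty(\R^d,\cP)$ to $\cF$ is onto. The evaluation $\iota:K\to E$ at $x_0$ is injective and commutes with $\cJ$. Let $\pi:E\to K$ be the orthogonal projection onto $\iota(K)$ followed by $\iota^{-1}$. Then $\pi$ and $\pi^*$ commute with $\cJ$. Given $F\in\cF$, the map $A:=\pi^*F\,\pi$ is in $\cP$ by~\eqref{Bicommutant}, and $\iota^*A\,\iota=F$. If $(\chi_n)$ is an approximate identity at $x_0$, then $\Pi\,(\chi_nA)\,\Pi\to F$. The range is therefore dense in the finite-dimensional space $\cF$, which proves the claim.

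Let $\cF\ni z\mapsto\W_z$ be a linear right inverse, and $Z:=\{z\in\cF:|z|\le r\}$. By~\eqref{Schur}, we can fix $r>0$ so that $|F(T_0+\W_z)-z|\le r/2$ on $Z$. There is then a $\delta>0$ such that $|F(T)-z|\le r$ for every admissible $T$ with $\|T-T_0-\W_z\|\le2\,\delta$. Choose $\V_1\in C_{\rm c}^\infty(\R^d,\cP)$ with $\|\V_1-\V_0\|\le\delta$. Set $\V_z:=\V_1-\W_z$, and let $\Omega$ contain all the supports.

For $(T_z)$ as in the statement, $z\mapsto z-F(T_z)$ maps $Z$ continuously into itself. By Brouwer's theorem, $F(T_z)=0$ for some $z$.
\end{proof}

\section{Existence of zero modes}\label{Sec:Zero}

Let $\Omega$, $Z$, $\V$ and $\delta$ be given by Proposition~\ref{Prop:Stable}, and fix $\chi\in C_{\rm c}^\infty(\R^d,\R)$ equal to $1$ on $\Omega$. We transplant the model into an invertible \emph{background operator} $H$. This is either $D+m\,\beta$ on $\R^d$, or the Dirac operator of a closed spin manifold containing a flat ball, identified with a neighbourhood of the support of $\chi$.

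In both cases $HJ=\hat JH$ for $J\in\cJ$. On a manifold, this holds because $J$ commutes with $\mathrm{Spin}(d)\subset\cC$, and so defines a parallel endomorphism of the spinor bundle. Let
\[
\Gamma:=\chi\,(H^{-1}-D^{-1})\,\chi\,:\,X^*\to X\,.
\]

\begin{lem}\label{Lem:Transplant}
There is a $\delta'>0$ such that the following holds if the norm of $\Gamma$ is at most $\delta'$. Let $Q_z$ be admissible first order differential operators whose coefficients are families, with $\|Q_z-\V_z\|\le\delta/2$ for all $z$. Then, for some $z\in Z$, the equation $(H-Q_z)\,\psi=0$ has a nonzero solution in $H^{1/2}$.
\end{lem}

\begin{proof}
For $\delta'$ small, $(D^{-1}+\Gamma)^{-1}$ exists, is admissible, and is within $\delta/2$ of $D$. We apply Proposition~\ref{Prop:Stable} to $T_z:=(D^{-1}+\Gamma)^{-1}-Q_z$. It gives $z\in Z$ and $\phi\ne0$ such that $\phi=(D^{-1}+\Gamma)f$, where $f:=Q_z\phi$. The distribution $f$ is nonzero and compactly supported in $\Omega$. Hence $\psi:=H^{-1}f$ is nonzero and coincides with $\phi$ on $\Omega$, so that $Q_z\psi=f=H\psi$.
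\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Metric}]
A cut-off in normal coordinates gives a metric $g_1$ which is flat on a ball $B\subset\mathcal O$, equal to $g_0$ outside $\mathcal O$, and as close to $g_0$ as we wish in the uniform norm. If $g_1$ has harmonic spinors, we are done.

Otherwise, let $k(x,y)$ be the difference on $B\times B$ between the Green kernel of its Dirac operator and the kernel of $D^{-1}$. It is harmonic in $x$ and in $y$, hence smooth. Let $H$ be the Dirac operator of $R^2g_1$, with $R$ large. In Euclidean coordinates for this metric, $\Gamma$ has the kernel $R^{1-d}\,\chi(x)\,k(x/R,y/R)\,\chi(y)$. We fix $R$ so large that the norm of $\Gamma$ is at most $\delta'$.

By Proposition~\ref{Prop:AC}, we can choose $\W$ and an invertible $U$ for which the left-hand side of~\eqref{Conj} is at most $\delta/4$. With $U$ fixed, Lemma~\ref{Lem:Metric} provides metrics $g_z$, arbitrarily close to the flat one, such that $Q_z:=D-U_z^*D_{g_z}U_z$ satisfies $\|Q_z-\V_z\|\le\delta/2$. We extend $g_z$ by $R^2g_1$, and $U_z$ by $1$, outside $\Omega$. For $z$ and $\psi$ as in Lemma~\ref{Lem:Transplant}, we have $D_{g_z}(U_z\psi)=0$ on $\cM$. The metric $g=R^{-2}g_z$ has the required properties.
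\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Scalar}]
Choose $\W=W\beta$ and an invertible $U$ for which the left-hand side of~\eqref{Conj} is at most $\delta/4$. Let $H=D+m\,\beta$ with $m>0$. The symbol of $H^{-1}-D^{-1}$ is bounded by $m/|k|^2$. Since $d\ge3$, multiplication by $\chi$ maps $\dot H^1$ into $X$, and by duality $X^*$ into $\dot H^{-1}$. Hence $\Gamma=O(m)$. For $m$ small, Lemma~\ref{Lem:Transplant} applies to
\[
Q_z:=H-U_z^*\,(H-W_z\,\beta)\,U_z\,.
\]
For some $z$, the spinor $U_z\psi$ is thus a square integrable zero mode of $D+(m-W_z)\,\beta$. By scaling, $V(x):=W_z(x/m)/m$ has the required property.
\end{proof}

\section{The minimization problem}\label{Sec:Min}

We compare a lower bound for axisymmetric potentials with an upper bound for general ones.

\begin{prop}\label{Prop:Lower}
Let $p>d\ge2$, let $V\in L^p(\R^d,\R)$ be axisymmetric, and set $\lambda:=\lambda_1(V)$. Then $\lambda>0$. If $d=2$, we have
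\begin{equation}\label{Lower2}
\lambda\,\|V\|_p^p\ge\frac{\pi\,p}4\,\log\frac1{14\,p\,\lambda}\,.
\end{equation}
If $d\ge3$, there is a constant $c=c(d,p)>0$ such that $\lambda\,\|V\|_p^p\ge c$ whenever $\lambda\le c$.
\end{prop}

\begin{proof}
We may assume that $\lambda<1$, so that there is a normalized eigenfunction $\psi$ with $\|H_V\psi\|_2=\lambda$. By~\eqref{Axial}, $\lambda>0$. With $R:=1/(4\lambda)$, the same inequality gives $\int_{\rho\le R}|\psi|^2\le1/2$. Let $\phi:=\min\{1,(2\rho/R-1)_+\}\,\psi$. It is supported in $\{\rho\ge R/2\}$, and
\begin{equation}\label{Quasi}
\|H_V\phi\|_2^2\le(\lambda+2/R)^2\le162\,\lambda^2\,\|\phi\|_2^2\,.
\end{equation}

\step{Dimension $d\ge3$.} For $R$ large, a unit cube meeting the support of $\phi$ has at least $R/C$ disjoint images under rotations. The integral of $|V|^p$ on it is therefore at most $C\,\lambda\,\|V\|_p^p$. The H\"older and Sobolev inequalities on each cube give $\|V\phi\|_2\le C\,(\lambda\,\|V\|_p^p)^{1/p}\,\|\phi\|_{H^1}$, while $\|(D+\beta)\,\phi\|_2=\|\phi\|_{H^1}$. This contradicts~\eqref{Quasi} if $\lambda$ and $\lambda\,\|V\|_p^p$ are both small.

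\step{Dimension $d=2$.} In~\eqref{AB} we have $\mathsf{AB}+\mathsf{BA}=-\Sigma\,\mathsf L/\rho^2$ and $\mathsf L^2-\Sigma\,\mathsf L=-\partial_\theta^2-\frac14$. Hence
\[
\|\mathsf A\phi\|_2^2\le\|H_V\phi\|_2^2+\frac14\int\frac{|\phi|^2}{\rho^2}\le178\,\lambda^2\,\|\phi\|_2^2\,.
\]
Let $u_\pm$ be the components of $\sqrt\rho\,\phi$ in the eigenspaces of the Hermitian involution $\beta\,e_\rho$. Then
\[
\|\mathsf A\phi\|_2^2=\sum_\pm\iint\big|\pm\partial_\rho u_\pm+(1-V)\,u_\pm\big|^2\,d\rho\,d\theta\,.
\]
On $(R/2,+\infty)$, the operators $\pm\partial_\rho+1-V$ are inverted by kernels of the form $\exp\big(-\int_s^{s'}(1-V)\big)$ with $s<s'$. As $1-V\ge(1-|V|^p)/p$, these kernels are bounded by $e^{\kappa/p}\,e^{-(s'-s)/p}$, where
\[
\kappa:=\int_{R/2}^{+\infty}|V|^p\,d\rho\le\frac{4\lambda}\pi\,\|V\|_p^p\,.
\]
Young's inequality gives $\|\phi\|_2\le p\,e^{\kappa/p}\,\|\mathsf A\phi\|_2\le14\,p\,\lambda\,e^{\kappa/p}\,\|\phi\|_2$, which implies~\eqref{Lower2}.
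\end{proof}

In the plane there is no square integrable zero mode to serve as a competitor. We use instead a periodic one, concentrated along a strongly corrugated curve.

\begin{prop}\label{Prop:Upper}
Let $p>d=2$ and $\kappa>0$. For every small enough $\lambda>0$, there is a potential $V$ with $\lambda_1(V)\le\lambda$ and $\lambda\,\|V\|_p^p\le\kappa\,\log(1/\lambda)$.
\end{prop}

\begin{proof}
Let $h$ be a smooth real function on $\R^2$ without critical points, and let $w$ be a smooth square root of $\partial_1h-i\,\partial_2h$. Then $(\partial_1+i\,\partial_2)\,w=M\,\bar w$ with $M:=\Delta h/(2\,|\nabla h|)$. Thus $\Psi:=(w,-i\,\bar w)^\top$ satisfies
\[
(D+M\beta)\,\Psi=0\,,\qquad|\Psi|^2=2\,|\nabla h|\,.
\]

Let $\gamma(x_1):=A\sin x_1$, $\varsigma(x_1):=\int_0^{x_1}(1+\gamma'^2)^{1/2}$ and $\ell:=\varsigma(2\pi)\ge4A$. With $\tau:=x_2-\gamma(x_1)$, we extend the arclength of the curve $\{\tau=0\}$ by
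\[
s(x):=\varsigma(x_1)+\frac{\gamma'(x_1)}{\varsigma'(x_1)}\,\tanh\tau\,.
\]
The functions $s-\ell\,x_1/(2\pi)$ and $\nabla s$ are bounded and periodic in $x_1$, and $|\nabla s|=1$ where $\tau=0$. Choose $b>0$ such that $|\nabla s|\le2$ where $|\tau|\le b$. Let $h_0$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-b]$ and to $1$ on $[b,+\infty)$. We take
\[
h:=h_0(\tau)+\eps\,\tanh x_2\,,
\]
so that $\partial_2h>0$. On the cell $Y:=(0,2\pi)\times\R$, we have $\int_Y|\nabla h|\to\ell$ and $\limsup\int_Y|\nabla h|\,|\nabla s|^2\le4\,\ell$ as $\eps\to0$. We fix $\eps>0$ such that
\[
\int_Y|\Psi|^2\,|\nabla s|^2\le9\,I\,,\qquad I:=\int_Y|\Psi|^2\,.
\]
The function $M$ is bounded. For $|x_2|\ge A+b$, we have $M=-\tanh x_2$ and $|\Psi|^2\le8\,\eps\,e^{-2|x_2|}$.

Let $\vartheta(r):=\min\{1,(2-|r|)_+\}$. With $L:=5/\lambda$, set
\[
\eta:=\vartheta\Big(\frac sL\Big)\,\vartheta\Big(\frac{x_2}{2\log L}\Big)\,,\qquad V:=(1-M)\,\mathbf 1_{\{\eta\ne0\}}\,.
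\]
Then $H_V(\eta\Psi)=e(\nabla\eta)\,\Psi$. The set $\{|s|\le2L\}$ meets at most $4L/\ell+O(1)$ translates of $Y$, and $\{|s|\le L\}$ contains at least $2L/\ell-O(1)$ of them. The derivative of the second factor of $\eta$ contributes $O(L^{-3/2})$ to $\|H_V(\eta\Psi)\|_2$. Hence, as $L\to+\infty$,
\[
\|H_V(\eta\Psi)\|_2^2\le\big(36+o(1)\big)\,\frac I{\ell\,L}\,,\qquad\|\eta\Psi\|_2^2\ge\big(2-o(1)\big)\,\frac{L\,I}\ell\,.
\]
So $\lambda_1(V)\le5/L=\lambda$ for $L$ large. Finally, $|V|\le2$ outside a fixed strip, and $V=0$ for $|x_2|>4\log L$. Therefore
\[
\|V\|_p^p\le\big(64\,\pi\,2^p+o(1)\big)\,\ell^{-1}\,L\log L\,.
\]
It suffices to have chosen $A$ such that $320\,\pi\,2^p<\kappa\,\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Breaking}]
Assume that $V$ is optimal and axisymmetric, and let $\lambda=\Lambda(\nu)=\lambda_1(V)$. By Proposition~\ref{Prop:Lower}, $\lambda>0$, so that $\nu<\nu_*$.

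If $d\ge3$, then $\nu_*$ is finite by Theorem~\ref{Thm:Scalar}. Proposition~\ref{Prop:Lower} then gives $\lambda\ge c\,\min\{1,\nu_*^{-p}\}$.

If $d=2$ and $\lambda$ is small, we apply Proposition~\ref{Prop:Upper} with $\kappa=1/2$ and with $\lambda/2$ in place of $\lambda$. It gives a potential $V'$ with $\lambda_1(V')\le\lambda/2$ and $\lambda\,\|V'\|_p^p\le\log(2/\lambda)$. Since $\pi p/4>1$, it follows from~\eqref{Lower2} that $\|V'\|_p\le\|V\|_p$ when $\lambda$ is below a threshold depending only on $p$. This contradicts the optimality of $V$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Soler}]
Let $\nu\in(0,\nu_*)$ be such that $\Lambda(\nu)=\omega$. Any solution of~\eqref{Soler} satisfies $\Lambda(\|V\|_p)\le\lambda_1(V)\le\omega$, hence $\|V\|_p\ge\nu$. By~\cite[Theorem~1.1 and Section~4]{GV}, there is an optimal potential with $\|V\|_p=\nu$ and eigenvalue $\omega$, whose eigenfunction solves~\eqref{Soler} after multiplication by a constant. So ground states exist, and they satisfy $\|V\|_p=\nu$. Their potentials are optimal for $\Lambda(\nu)$, and Theorem~\ref{Thm:Breaking} applies.
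\end{proof}

\appendix
\section{Appendix: the sum over permutations}\label{App}

We compute the sum $S$ in~\eqref{S} for the frequencies~\eqref{freq}. The numbers $|k_a|^2$ are $1$, $1$, $2$ and $6$. With $y_{ab}:=|k_a+k_b|^{-2}$, we have
\[
y_{12}=y_{34}=\tfrac12\,,\qquad y_{13}=y_{24}=\tfrac15\,,\qquad y_{14}=y_{23}=\tfrac13\,.
\]
Since $\sum_ak_a=0$ and $\det(k_1,k_2,k_3)=1$, the determinant $\det(k_a,k_b,k_c)$ is the signature of $(a,b,c,l)$. The summand is unchanged when the order of the four indices is reversed. We group the two terms corresponding to each of the pairs $(a,l)=(1,2)$, $(1,3)$, $(1,4)$, $(2,3)$, $(2,4)$, $(3,4)$, in this order, and find
\begin{align*}
\frac S2&=\big(\tfrac15-\tfrac13\big)-\tfrac12\big(\tfrac12-\tfrac13\big)+\tfrac16\big(\tfrac12-\tfrac15\big)+\tfrac12\big(\tfrac12-\tfrac15\big)-\tfrac16\big(\tfrac12-\tfrac13\big)+\tfrac1{12}\big(\tfrac15-\tfrac13\big)\\
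&=\frac{-24-15+9+27-5-2}{180}=-\frac1{18}\,.
\end{align*}

\end{document}
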